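# Level spacing and Minami estimates for continuum operators via the Hellmann–Feynman formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate the probability that two consecutive eigenvalues of a self-adjoint operator with random parameters are close. The estimate is linear in the gap and does not require the pair to be isolated from the rest of the spectrum.

For continuum Anderson models at low energy, in any dimension, we deduce a linear level spacing estimate and a Minami estimate that is quadratic in the length of the energy interval, both with polynomial volume factors. Under localization we obtain Minami's inequality in its classical form for all intervals of length at least $\exp(-L^{1/3})$, where $L$ is the side of the box.

We also prove that, for almost every deformation of finite smoothness of a given domain, the Dirichlet eigenvalues are separated by polynomially large gaps.

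## 1. Introduction

Let $\Lambda$ be a bounded open set in $\mathbb R^d$. We consider the eigenvalues $\lambda_1\le\lambda_2\le\dots$ of the continuum Anderson problem
$$
\begin{aligned}
H^\Lambda_\omega u:=-\Delta u+V_0u+\sum_{a\in\mathbb Z^d}\omega_aW_au&=\lambda u&&\text{in }\Lambda,\\
u&=0&&\text{on }\partial\Lambda .
\end{aligned}\tag{1.1}
$$
Here the $W_a$ are non-negative bumps and the $\omega_a$ are independent random variables. Precise assumptions are given in Section 3.1. We denote by $\mathcal N_\Lambda(I)$ the number of eigenvalues in an interval $I$, counted with multiplicity. In this introduction $\Lambda$ is a cube of side $L\ge1$.

For the Anderson model on the lattice, Minami [17] proved that
$$
\mathbb E\big[\mathcal N_\Lambda(I)(\mathcal N_\Lambda(I)-1)\big]\le C(|I|L^d)^2 .\tag{1.2}
$$
This inequality underlies the theory of eigenvalue statistics in the localized regime, see [10]. Its proof uses that each random variable multiplies an operator of rank one. In (1.1) the rank is infinite, and it has been an open problem whether a bound quadratic in $|I|$ holds for $d\ge2$. A proof was proposed in [4], but the erratum to that paper reports a gap. For $d=1$ we refer to Klopp [12].

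The best results known to us for $d\ge2$ are those of Dietlein and Elgart [7]. For energies below an explicit threshold, small $\delta$ and $|I|$, and every $p$, they prove
$$
\mathbb P(\text{some gap is less than }\delta)\le C_pL^{2d}|\log\delta|^{-p},\qquad
\mathbb P(\mathcal N_\Lambda(I)\ge2)\le C_pL^{4d}|I|\,\big|\log|I|\big|^{-p}.
$$
Below a threshold of the same form, and without using localization, we prove
$$
\mathbb P(\text{some gap is at most }\delta)\le CL^{3d}\delta,\qquad
\mathbb E\big[(\mathcal N_\Lambda(I)-1)_+\big]\le CL^{3d}|I|^2 .
$$
Where the fractional moment condition for localization holds, we deduce (1.2) itself for all $|I|\ge\exp(-L^{1/3})$. We do not obtain the exact volume factor of (1.2) for shorter intervals or without localization.

A related question concerns the problem
$$
-\Delta u=\lambda u\ \text{ in }\Phi(\Omega),\q\quad u=0\ \text{ on }\partial\Phi(\Omega),\tag{1.3}
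$$
where $\Phi$ deforms a fixed domain $\Omega$. By Micheletti [16] and Uhlenbeck [19], the spectrum is simple for generic $\Phi$. Recent work on generic spectra includes [9, 18]. Generic simplicity gives no lower bound for $\lambda_{j+1}-\lambda_j$, and we know of polynomial bounds only for explicit spectra, such as those of rectangles [2]. We prove that $\lambda_{j+1}-\lambda_j\ge c\,j^{-\kappa}$ for almost every $\Phi$ of finite smoothness.

Our starting point is the approach of Lamberti, Pauly and Zaccaron [14], which goes back to [13]. They transport the problem to fixed spaces and work with symmetric functions of the eigenvalues, which stay regular at crossings. The splitting of an eigenvalue is described there by a Hellmann–Feynman matrix, and the parameter may be infinite-dimensional.

We apply this point of view to the sum of *all* the first $j$ eigenvalues. Up to a quadratic term this function is concave, so its second derivative is a measure of controlled mass. We show that a small gap $\lambda_{j+1}-\lambda_j$ consumes a definite amount of this mass, determined by the Hellmann–Feynman matrix of the pair. This is done in Section 2, and the applications are in Section 3.

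Three further ideas are borrowed. The use of the local Neumann gap to split low eigenvalues, and the weighted problem that turns a shift of the random variables into a shift of the energy, come from [7]. The pointwise identity $|(u+\mathrm iv)^2|=u^2+v^2$ is the mechanism of the classical proofs of generic simplicity.

## 2. Level spacing in an abstract framework

Let $\mathsf H$ be an infinite-dimensional real Hilbert space, and let $\mathsf V$ be a Hilbert space densely and compactly embedded in $\mathsf H$. Let $T$ be a compact interval. We assume that $t\mapsto q_t$ is a $C^2$ map from $T$ to the bounded symmetric bilinear forms on $\mathsf V$, and that $q_t(v,v)+c\|v\|_{\mathsf H}^2\ge c^{-1}\|v\|_{\mathsf V}^2$ for some $c>0$. A dot denotes differentiation in $t$.

The eigenvalues $\lambda_1(t)\le\lambda_2(t)\le\dots$ of $q_t$ are continuous. By an *eigenbasis at $t$* we mean any corresponding $\mathsf H$-orthonormal sequence of eigenvectors $u_1,u_2,\dots$. No regularity in $t$ is required of it. We set $S_0=0$ and $S_i=\lambda_1+\dots+\lambda_i$. By Ky Fan's principle [8],
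$$
S_i(t)=\min\Big\{\sum_{l\le i}q_t(v_l,v_l):\ v_1,\dots,v_i\in\mathsf V\text{ orthonormal in }\mathsf H\Big\}.\tag{2.1}
$$

We fix $j\ge1$ and set $g=\lambda_{j+1}-\lambda_j$. Given an eigenbasis at $t$, the Hellmann–Feynman matrix has entries $m_{ik}=\dot q_t(u_i,u_k)$. We define
$$
x=m_{j+1,j+1}-m_{jj},\qquad y=2m_{j,j+1},\qquad \Theta=\sqrt{x^2+y^2}.
$$
If the forms are extended complex *bilinearly*, then
$$
\Theta=|\dot q_t(U,U)|,\qquad U=u_j+\mathrm iu_{j+1}.\tag{2.2}
$$

**Definition 2.1.** We say that the family has *bounds $(\alpha,\beta)$ on $T$* if, for all $t,t'\in T$ and every eigenbasis at $t$,

- (i) $\sum_{i\le j+1}|m_{ii}|\le\alpha$;
- (ii) $|\ddot q_{t'}(v,v)|\le\beta\|v\|_{\mathsf H}^2$ for all $v$ in the span of $u_1,\dots,u_{j+1}$.

We assume such bounds and set $\Sigma_i(t)=S_i(t)-i\beta t^2/2$.

**Lemma 2.2.** *For $i\le j+1$ the function $\Sigma_i$ is concave. At every interior point where $S_i$ is differentiable, $S_i'=\sum_{l\le i}m_{ll}$ for every eigenbasis.*

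*Proof.* We use $u_1,\dots,u_i$ in (2.1) at the point $t+h$. Taylor's formula gives
$$
S_i(t+h)\le S_i(t)+h\sum_{l\le i}m_{ll}+\tfrac12i\beta h^2 .
$$
Thus $\Sigma_i$ has a supporting line from above at every point. Both claims follow. ∎

Consider the interior points at which $S_{j-1},S_j,S_{j+1}$ are differentiable and the limit
$$
\Sigma_j''(t)=\lim_{h\to0}h^{-2}\big(\Sigma_j(t+h)+\Sigma_j(t-h)-2\Sigma_j(t)\big)
$$
exists and is finite. By concavity they have full measure. At these points we set
$$
Y=(g')^2-2g\,\Sigma_j'' ,
$$
and elsewhere we set $Y=+\infty$. Since $Y$ is defined through difference quotients of eigenvalues, it is a Borel function of $t$ and of any further parameters on which the eigenvalues depend continuously.

**Lemma 2.3.** *For every $t$ and every eigenbasis at $t$ we have $\Theta^2\le Y(t)$.*

*Proof.* We may assume $Y(t)<\infty$. Then $g'=x$ by Lemma 2.2. In (2.1) we use $u_1,\dots,u_{j-1}$ and a unit vector in the span of $u_j,u_{j+1}$. On the unit circle of this span, the minimum of $q_t+h\dot q_t$ is
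$$
\lambda_j+hm_{jj}+\tfrac12\Big(g+hx-\sqrt{(g+hx)^2+h^2y^2}\Big).
$$
Adding the resulting inequalities for $h$ and $-h$, we get
$$
\Sigma_j(t+h)+\Sigma_j(t-h)-2\Sigma_j(t)\le g-\tfrac12\sum_\pm\sqrt{(g\pm hx)^2+h^2y^2}.
$$
If $g>0$, the right-hand side equals $-h^2y^2/(2g)+o(h^2)$. Hence $y^2\le-2g\Sigma_j''$. If $g=0$, it equals $-|h|\Theta$, while the left-hand side is $O(h^2)$. Hence $\Theta=0$. ∎

We can now prove the main estimate.

**Theorem 2.4.** *If the family has bounds $(\alpha,\beta)$ on $T$, then for every $\delta>0$*
$$
\int_{\{t\in T:\ g(t)\le\delta\}}Y\,dt\le(10\alpha+4j\beta|T|)\,\delta .
$$

*Proof.* Let $\sigma=-D^2\Sigma_j$ in the sense of distributions on the interior of $T$. It is a non-negative measure whose absolutely continuous part has density $-\Sigma_j''$. Since $|S_j'|\le\alpha$, its mass satisfies $|\sigma|\le2\alpha+j\beta|T|$. Moreover,
$$
\int_{\{g\le\delta\}}(-2g\Sigma_j'')\,dt\le2\delta|\sigma| .
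$$
Next, $g=\Sigma_{j+1}+\Sigma_{j-1}-2\Sigma_j$. Thus $g'$ has bounded variation, $|g'|\le\alpha$, and $D^2g\le2\sigma$ by concavity. Let $\phi=(\delta-g)_+$, so that $0\le\phi\le\delta$. Since $g'=0$ almost everywhere on $\{g=\delta\}$, integration by parts yields
$$
\int_{\{g\le\delta\}}(g')^2dt=-\int_T\phi'g'\,dt\le\int\phi\,d(D^2g)+2\alpha\delta\le2\delta|\sigma|+2\alpha\delta .
$$
It remains to add the two estimates. ∎

Now let the forms depend on $\omega=(\omega_a)\in\prod_aT_a$, where $a$ ranges over a finite or countable set, and let the eigenvalues be continuous in the product topology. We denote by $\Theta_a$ and $Y_a$ the above quantities for the variable $t=\omega_a$, the other variables being frozen.

**Corollary 2.5.** *Let the $\omega_a$ be independent, with densities bounded by $\rho_+$, and let $\mathcal B\subset\{g\le\delta\}$ be a Borel set. Assume that the family has bounds $(\alpha_a,\beta_a)$ on every segment in the direction $a$ that meets $\mathcal B$. Assume also that, at each point of $\mathcal B$, some eigenbasis satisfies $\sum_a\Theta_a^2\ge\theta>0$. Then*
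$$
\mathbb P(\mathcal B)\le\frac{\rho_+\delta}{\theta}\sum_a\big(10\alpha_a+4j\beta_a|T_a|\big).
$$

*Proof.* By Lemma 2.3, $\theta\,\mathbb P(\mathcal B)\le\sum_a\mathbb E[1_{\mathcal B}Y_a]$. In the term with index $a$ we integrate first in $\omega_a$ and apply Theorem 2.4. ∎

**Remark 2.6.** The neighbouring gaps $\lambda_j-\lambda_{j-1}$ and $\lambda_{j+2}-\lambda_{j+1}$ do not enter these estimates. The reason is that all interactions between eigenvalues contribute to $S_j''$ with the same sign. Hence there is no need to isolate a cluster, or to split it step by step as in [7].

## 3. Applications to continuum operators

### 3.1. Schrödinger eigenvalues

In this subsection we consider problem (1.1), for $d\ge1$, under the following assumptions:

- $V_0$ is bounded, measurable and non-negative;
- $W_a$ is measurable and not almost everywhere zero, $0\le W_a\le1$, and $W_a$ vanishes outside the open cube $Q_a$ of side $\ell$ centred at $a$;
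- every point lies in at most $K$ of these cubes, and $W:=\sum_aW_a\ge w>0$;
- the $\omega_a$ are independent, with a common bounded density $\rho$ supported in $[0,1]$.

We fix an energy
$$
0<E_1<E_*:=\frac{\pi^2w}{2K\ell^2}.
$$
Let $N$ be the number of cubes $Q_a$ that meet $\Lambda$. From now on, sums over $a$ run over these cubes. If $\Lambda$ is a cube of side $L\ge1$, then $N\le CL^d$. The constants $C,c>0$ may depend on the model and on $E_1$, but not on $\Lambda$.

To apply Section 2, we make the following choices:

- $\mathsf V=H_0^1(\Lambda)$, with functions extended by zero, and $\mathsf H=L^2(\Lambda,\nu\,dx)$, where $\nu=1$ or $\nu=W$;
- for fixed $E\in[0,E_1]$, and for $0\le\omega_a\le3$,
$$
q_\omega(u,u)=\int|\nabla u|^2+\Big(V_0+\sum_a\omega_aW_a-E\Big)u^2 .
$$

We denote the eigenvalues by $\mu_j$, and write $g_j=\mu_{j+1}-\mu_j$. For $\nu=1$ and $E=0$ we have $\mu_j=\lambda_j$. In all cases $\beta=0$, and $\Theta_a=|\int W_aU^2|$ by (2.2). Since $0\le W_a\le\nu$, each $\mu_j$ is non-decreasing and $1$-Lipschitz in each variable. We need three lemmas.

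**Lemma 3.1.** *Let $U\in H^1_0(\Lambda;\mathbb C)$ and $c_a=\int W_aU/\int W_a$. Then*
$$
\sum_a\int W_a|U-c_a|^2\le\frac w{2E_*}\int|\nabla U|^2,\qquad
\sum_a\Big|\int W_aU^2\Big|\ge\int W|U|^2-\frac w{E_*}\int|\nabla U|^2 .
$$

*Proof.* By Poincaré's inequality on $Q_a$,
$$
\int W_a|U-c_a|^2=\min_{c\in\mathbb C}\int W_a|U-c|^2\le\frac{\ell^2}{\pi^2}\int_{Q_a}|\nabla U|^2 .
$$
Summation gives the first claim. We also have
$$
\int W_aU^2=c_a^2\int W_a+\int W_a(U-c_a)^2,\qquad
\int W_a|U|^2=|c_a|^2\int W_a+\int W_a|U-c_a|^2 .
$$
Hence $|\int W_aU^2|\ge\int W_a|U|^2-2\int W_a|U-c_a|^2$, and the second claim follows. ∎

**Lemma 3.2.** *For every eigenbasis and every $a$,*
$$
\sum_{\mu_i\le E_1+1}\int W_au_i^2\le C .
$$
*In particular, at most $CN$ eigenvalues lie below $E_1+1$. Moreover, the family has bounds $(C,0)$ on every segment in a coordinate direction on which $\mu_j\le E_1+1$.*

*Proof.* The weight $\nu$ is bounded above and below by positive constants. After adding a constant to the operator, we may assume that its potential is non-negative. It then generates a submarkovian semigroup on $L^2(\Lambda,\nu\,dx)$, and Nash's inequality holds with a constant independent of $\Lambda$ and $\omega$. By [6, Section 2.4], the heat kernel at time one is uniformly bounded. Thus $\sum_ie^{-\mu_i}u_i(x)^2\le C$ almost everywhere, which proves the first claim.

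The second claim follows by summing over $a$, and the third by noting that $\int W_au_{j+1}^2\le1$. ∎

Fix $\eta_0\in(0,1/4]$ such that $E_1+4w\eta_0<E_*$. If $\nu=W$ and $u$ is a normalized eigenfunction with eigenvalue at most $4\eta_0$, then $\int|\nabla u|^2\le E_1/w+4\eta_0$. Therefore
$$
\frac w{E_*}\int|\nabla u|^2\le1-c_0\tag{3.1}
$$
for a constant $c_0>0$. The next lemma is a standard Wegner estimate, in the form that we need.

**Lemma 3.3.** *Let $\nu=W$, and let the $\omega_a\in[0,3]$ be independent with bounded densities $\rho_a$. For every interval $J\subset[-4\eta_0,4\eta_0]$,*
$$
\mathbb E\,\#\{j:\mu_j\in J\}\le2|J|\sum_a\|\rho_a\|_\infty .
$$

*Proof.* The operator $A_\omega$ associated with $q_\omega$ is affine in $\omega_a$, with slope $B_a=W_a/W\ge0$. Set $\phi_a=B_a^{1/2}1_\Lambda/(\int W_a)^{1/2}$, so that $\|\phi_a\|_{\mathsf H}\le1$. By Lemma 3.1 and (3.1), a normalized eigenfunction $u$ with eigenvalue in $J$ satisfies
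$$
\sum_a\langle B_a^{1/2}\phi_a,u\rangle_{\mathsf H}^2=\sum_a\frac{(\int W_au)^2}{\int W_a}\ge\frac12 .
$$
Hence the number of such eigenvalues is at most $2\sum_a\langle B_a^{1/2}\phi_a,1_J(A_\omega)B_a^{1/2}\phi_a\rangle_{\mathsf H}$. We conclude by the spectral averaging inequality [5]: if $A$ is self-adjoint and $B\ge0$ is bounded, then
$$
\int_{\mathbb R}\langle B^{1/2}\phi,1_J(A+tB)B^{1/2}\phi\rangle\,dt\le|J|\,\|\phi\|^2 .\qquad∎
$$

Let $I\subset[0,E_1]$ be an interval with midpoint $E$, and take $\nu=W$. Since $W\ge w$, the min-max principle gives
$$
\mathcal N_\Lambda(I)\le\#\{j:|\mu_j|\le\varepsilon\},\qquad\varepsilon=\frac{|I|}{2w}.\tag{3.2}
$$
Subdividing $I$ if necessary, we deduce from Lemma 3.3 that
$$
\mathbb E\,\mathcal N_\Lambda(I)\le CN|I| .\tag{3.3}
$$

**Theorem 3.4 (Level spacing).** *For every bounded open set $\Lambda$ and every $\delta>0$,*
$$
\mathbb P\big(\exists j:\ \lambda_{j+1}\le E_1,\ \lambda_{j+1}-\lambda_j\le\delta\big)\le CN^3\delta .
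$$

*Proof.* Take $\nu=1$, $E=0$, $T_a=[0,1]$ and $\mathcal B_j=\{\lambda_{j+1}\le E_1,\ g_j\le\delta\}$. On $\mathcal B_j$, Lemma 3.1 gives $\sum_a\Theta_a\ge2w(1-E_1/E_*)$. Hence $\sum_a\Theta_a^2\ge c/N$.

On every coordinate segment that meets $\mathcal B_j$ we have $\lambda_j\le E_1+1$. Lemma 3.2 and Corollary 2.5 therefore give $\mathbb P(\mathcal B_j)\le CN^2\delta$. Finally, $\mathcal B_j$ is empty for $j>CN$. ∎

To gain a second factor $|I|$ we need some regularity of $\rho$. The uniform distribution is allowed.

**Theorem 3.5 (Minami estimate).** *Assume that $\rho$ has bounded variation on $\mathbb R$. For every bounded open set $\Lambda$ and every interval $I\subset[0,E_1]$,*
$$
\mathbb E\big[(\mathcal N_\Lambda(I)-1)_+\big]\le CN^3|I|^2 .
$$

*Proof.* We use $\nu=W$, with $E$ and $\varepsilon$ as in (3.2), and set $\eta=\eta_0/N$. If $\varepsilon>\eta$, the claim follows from (3.3). So let $\varepsilon\le\eta$, and let $X_\tau$ be the number of indices $j$ with $\mu_j,\mu_{j+1}\in[\tau-\varepsilon,\tau+\varepsilon]$. By (3.2), it suffices to estimate $\mathbb EX_0$.

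*Step 1.* Since $\sum_aW_a=\nu$ in $\Lambda$,
$$
\mu_j\big(\omega+\tau(1,\dots,1)\big)=\mu_j(\omega)+\tau .\tag{3.4}
$$
Set $\rho^*(t)=\rho(t)+|D\rho|([t-\eta,t])$. For $0\le\tau\le\eta$ we have $\rho(\cdot-\tau)\le\rho^*$ almost everywhere. The function $\rho^*$ is supported in $[0,1+\eta]$, its variation is at most $3\operatorname{Var}\rho$, and its integral is $1+\eta\operatorname{Var}\rho$. Thus the measure $\mathbb P^*$ with density $\prod_a\rho^*(\omega_a)$ has mass at most $e^{\operatorname{Var}\rho}$.

By (3.4), $\mathbb EX_0\le\int X_\tau\,d\mathbb P^*$ for $0\le\tau\le\eta$. Averaging in $\tau$, we get
$$
\mathbb EX_0\le\frac{2\varepsilon}\eta\int Z\,d\mathbb P^*,\qquad Z=\#\{j:|\mu_j|\le2\eta,\ g_j\le2\varepsilon\}.\tag{3.5}
$$

*Step 2.* Let $\chi$ be the continuous, piecewise affine function equal to $1$ on $[-2\eta,2\eta]$, equal to $0$ outside $[-3\eta,3\eta]$, and affine on the two remaining intervals. If $j$ is counted by $Z$, then $\mu_{j+1}\le4\eta$. Lemma 3.1 and (3.1) then give $\sum_a\Theta_a\ge2c_0$. By the Cauchy–Schwarz inequality and Lemma 2.3,
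$$
Z\le CN\sum_{a,j}\chi(\mu_j)\,1_{\{g_j\le2\varepsilon\}}\,Y_{a,j},\tag{3.6}
$$
where $Y_{a,j}$ is the function $Y_a$ for the index $j$.

Freeze all variables except $t=\omega_a$, and set $h(t)=\chi(\mu_j(t))\rho^*(t)$. For almost every $s>0$, the set $\{h>s\}$ is, up to a null set, a union of finitely many intervals. Their number $n(s)$ satisfies $2\int n(s)\,ds=\operatorname{Var}h$. On each of these intervals Lemma 3.2 and Theorem 2.4 apply. Integrating in $s$, we obtain
$$
\int h\,1_{\{g_j\le2\varepsilon\}}Y_{a,j}\,dt\le C\varepsilon\operatorname{Var}h
\le C\varepsilon\Big(\int\chi(\mu_j)\,d|D\rho^*|+\int|\partial_a\chi(\mu_j)|\,\rho^*dt\Big).\tag{3.7}
$$

*Step 3.* We integrate the two terms in parentheses in the remaining variables, and sum over $a$ and $j$.

For the second term, $\partial_a\mu_j\ge0$ and $\sum_a\partial_a\mu_j=1$ almost everywhere, by (3.4). By Lemma 3.3, its total contribution is at most
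$$
\eta^{-1}\int\#\{j:|\mu_j|\le3\eta\}\,d\mathbb P^*\le CN .
$$

For the first term, fix $a$ and $t$. If we replace $\omega_a=t$ by a variable uniformly distributed on $[t,t+\eta]$, every eigenvalue moves by at most $\eta$. Lemma 3.3 thus bounds the integral of $\sum_j\chi(\mu_j)$ in the remaining variables by $C\eta(N+\eta^{-1})\le C$. The total contribution is again at most $CN$.

By (3.6) and (3.7), $\int Z\,d\mathbb P^*\le CN^2\varepsilon$. Hence $\mathbb EX_0\le CN^3\varepsilon^2$ by (3.5). ∎

The volume factor can be improved under localization. Let $1_x$ be the indicator function of the unit cube centred at $x\in\mathbb Z^d$. We say that the *fractional moment condition* holds on $[0,E_1]$ if there are $\vartheta\in(0,1)$ and $m,C>0$ such that
$$
\mathbb E\big\|1_x(H_\omega^\Lambda-E-\mathrm i\varepsilon)^{-1}1_y\big\|^\vartheta\le Ce^{-m|x-y|}\tag{3.8}
$$
for all rectangular boxes $\Lambda$, all $x,y$, all $E\in[0,E_1]$ and all $\varepsilon\in(0,1]$. For results establishing bounds of this kind near the bottom of the spectrum, see [1, 3].

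**Corollary 3.6.** *Assume that $\rho$ has bounded variation and that (3.8) holds. For every cube $\Lambda$ of side $L\ge1$ and every interval $I\subset[0,E_1]$,*
$$
\mathbb E\big[\mathcal N_\Lambda(I)(\mathcal N_\Lambda(I)-1)\big]\le C(|I|L^d)^2\Big(1+L^{-d}\big|\log|I|\big|^{3d}\Big).
$$
*In particular, Minami's inequality (1.2) holds whenever $|I|\ge\exp(-L^{1/3})$. Moreover, for every $\varrho<1$ the left-hand side is at most $C_\varrho(|I|L^d)^{1+\varrho}$ whenever $|I|L^d\le1$.*

The proof combines Theorem 3.5 with a decoupling into small boxes, of the kind used in [10]. It is given in the Appendix.

### 3.2. Helmholtz eigenvalues

In this subsection we consider problem (1.3), for $d\ge2$, under the following assumptions:

- $\Omega$ is a domain of class $C^2$ with $\overline\Omega\subset(-\pi,\pi)^d$;
- $(e_a)$ is the real trigonometric orthonormal basis of $L^2(\mathbb T^d;\mathbb R^d)$, where $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, and $k_a\in\mathbb Z^d$ is the frequency of $e_a$;
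- $\psi_a=\gamma(1+|k_a|^2)^{-s/2}e_a$ with $s>d+2$, so that $\sum_a\|\psi_a\|_{C^2}<\infty$;
- the $\omega_a\in[-1,1]$ are independent, with uniformly bounded densities.

We set
$$
\Phi_\omega=\mathrm{id}+\sum_a\omega_a\psi_a,\qquad\Omega_\omega=\Phi_\omega(\Omega).
$$
We take $\gamma>0$ so small that $J=D\Phi_\omega$ always satisfies $|J-\mathrm{Id}|\le1/2$. Then $\Phi_\omega$ is a diffeomorphism of class $C^p$ for every integer $p<s-d$, and the domains $\Omega_\omega$ are uniformly of class $C^2$. Their eigenvalues satisfy $c\le\lambda_j\le Cj^{2/d}$. Constants are now independent of $j$ and $\omega$.

As in [14], we pull the problem back to $\Omega$. The map $u\mapsto v=(\det J)^{1/2}u\circ\Phi_\omega$ is unitary in $L^2$. We may therefore take $\mathsf H=L^2(\Omega)$, $\mathsf V=H_0^1(\Omega)$ and
$$
q_\omega(v,v)=\int_\Omega\Big|J^{-\top}\big(\nabla v-\tfrac12v\nabla\log\det J\big)\Big|^2 .
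$$
This form depends smoothly on $\Phi_\omega\in C^2$ and is uniformly equivalent to $\|v\|_{H^1}^2$. For $i=1,2$, its $i$-th derivative in $\omega_a$ is bounded by $C\|\psi_a\|_{C^2}^i\|v\|_{H^1}^2$. Hence Definition 2.1 holds on $T_a=[-1,1]$, with
$$
\sum_a(\alpha_a+j\beta_a)\le Cj^{1+2/d}.\tag{3.9}
$$

We write $\partial_\psi q$ for the derivative of the form when $\Phi_\omega$ is varied in the direction $\psi\in C^2$. The next lemma is Hadamard's formula, with its off-diagonal entries.

**Lemma 3.7.** *Let $u,\tilde u$ be real eigenfunctions on $\Omega_\omega$, with eigenvalues $\lambda,\tilde\lambda$ and pull-backs $v,\tilde v$. Let $\Psi=\psi\circ\Phi_\omega^{-1}$, and let $n$ be the outer unit normal. Then*
$$
\partial_\psi q(v,\tilde v)=-\int_{\partial\Omega_\omega}\partial_nu\,\partial_n\tilde u\ \Psi\cdot n+\frac{\tilde\lambda-\lambda}2\int_{\Omega_\omega}\Psi\cdot(u\nabla\tilde u-\tilde u\nabla u).
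$$

*Proof.* We differentiate, change variables, and test the eigenvalue equations with $u\operatorname{div}\Psi$ and $\tilde u\operatorname{div}\Psi$. This gives
$$
\partial_\psi q(v,\tilde v)=\int_{\Omega_\omega}\big(\operatorname{div}\Psi\,\mathrm{Id}-D\Psi-D\Psi^\top\big)\nabla u\cdot\nabla\tilde u-\frac{\lambda+\tilde\lambda}2\int_{\Omega_\omega}u\tilde u\operatorname{div}\Psi .
$$
The eigenfunctions belong to $H^2$, so we may apply the divergence theorem to
$$
(\nabla u\cdot\nabla\tilde u)\Psi-(\Psi\cdot\nabla u)\nabla\tilde u-(\Psi\cdot\nabla\tilde u)\nabla u .
$$
The first integral is then seen to equal
$$
-\int_{\partial\Omega_\omega}\partial_nu\,\partial_n\tilde u\ \Psi\cdot n-\int_{\Omega_\omega}\Psi\cdot\big(\lambda u\nabla\tilde u+\tilde\lambda\tilde u\nabla u\big).
$$
An integration by parts in the remaining term completes the proof. ∎

**Theorem 3.8.** *Let $\kappa_0=1+\frac2d+(1+\frac4d)(2s+d-2)$. For all $j\ge1$ and $\delta>0$,*
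$$
\mathbb P\big(\lambda_{j+1}(\Omega_\omega)-\lambda_j(\Omega_\omega)\le\delta\big)\le Cj^{\kappa_0}\delta .
$$
*Consequently, for almost every $\omega$ there is $c(\omega)>0$ such that*
$$
\lambda_{j+1}(\Omega_\omega)-\lambda_j(\Omega_\omega)\ge c(\omega)\,j^{-\kappa_0-2}\qquad\text{for all }j\ge1 .
$$

*Proof.* Let $U=u_j+\mathrm iu_{j+1}$ on $\Omega_\omega$, and let $\widetilde U$ be its pull-back. By Lemma 3.7,
$$
\Big|\partial_\psi q(\widetilde U,\widetilde U)+\int_{\partial\Omega_\omega}(\partial_nU)^2\,\Psi\cdot n\Big|\le Cg\,j^{1/d}\|\psi\|_\infty .\tag{3.10}
$$

Rellich's identity reads $\int_{\partial\Omega_\omega}|\partial_nU|^2x\cdot n=2(\lambda_j+\lambda_{j+1})$. Hence the maximum of $|\partial_nU|$, attained at some point $x_0=\Phi_\omega(y_0)$, is at least $c$.

The heat kernel bound gives $\|U\|_\infty\le C\lambda_{j+1}^{d/4}$. The global $W^{2,p}$ estimate [11, Theorem 9.13], with $p=2d$, then gives $\|\nabla U\|_{C^{1/2}}\le Cj^{2/d+1/2}$. Set $r=c_1j^{-1-4/d}$, with $c_1$ small. On $\partial\Omega_\omega\cap B_{2r}(x_0)$ we then have
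$$
\operatorname{Re}\frac{(\partial_nU)^2}{(\partial_nU(x_0))^2}\ge\frac12,\qquad n\cdot n(x_0)\ge\frac12 .
$$

Fix $\zeta\in C_c^\infty(B_1)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{1/2}$. We choose $\psi(y)=\zeta((y-y_0)/r)\,n(x_0)$, extended periodically. The boundary integral in (3.10) has modulus at least $cr^{d-1}$. Thus, for a small constant $c_2>0$,
$$
g\le\delta_j:=c_2r^{d-1}j^{-1/d}\quad\Longrightarrow\quad|\partial_\psi q(\widetilde U,\widetilde U)|\ge cr^{d-1}.
$$

Expand $\psi=\sum_ab_a\psi_a$. The series converges in $C^2$, and $\sum_ab_a^2\le C\|\psi\|_{H^s}^2\le Cr^{d-2s}$. By (2.2) and the Cauchy–Schwarz inequality,
$$
\sum_a\Theta_a^2\ge c\,r^{2s+d-2}\qquad\text{whenever }g\le\delta_j .
$$
For $\delta\le\delta_j$, the first claim now follows from Corollary 2.5 and (3.9). For $\delta>\delta_j$ it is trivial, because $j^{\kappa_0}\delta_j\ge c$.

Letting $\delta\to0$ shows that the spectrum is almost surely simple. The second claim follows from this and the Borel–Cantelli lemma. ∎

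**Remark 3.9.** Since $s$ and $\gamma$ are at our disposal, every bounded $C^2$ domain admits, for every finite $p$, arbitrarily $C^p$-small deformations with polynomially separated spectrum. The analogue for $C^\infty$ domains is false. In a smooth planar domain with positive boundary curvature, the whispering gallery quasimodes come in conjugate pairs. They force $\liminf_jj^\kappa(\lambda_{j+1}-\lambda_j)=0$ for every $\kappa$, see [15].

## 4. Appendix

### 4.1. Proof of Corollary 3.6

Write $I=[E-\varepsilon,E+\varepsilon]$ and $\mathcal N=\mathcal N_\Lambda(I)$. We first assume $\varepsilon\le\varepsilon_0L^{-d}$, with $\varepsilon_0$ small. Set
$$
r=A\log(1/\varepsilon),\qquad M=4\cdot3^d,\qquad I'=[E-M\varepsilon,E+M\varepsilon],
$$
where $A$ is a large constant. Theorem 3.5 and (3.3) apply to $I'$, after a slight increase of $E_1$. We claim that
$$
\mathbb E[\mathcal N(\mathcal N-1)]\le C\varepsilon^2(L^{2d}+L^dr^{3d}).\tag{4.1}
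$$
If $L\le10r$, this follows from Theorem 3.5, since $\mathcal N\le CL^d$.

Otherwise, tile $\Lambda$ by $n\le(L/r)^d$ congruent cubes $P_k$ of side between $r$ and $2r$, indexed by a box in $\mathbb Z^d$. Distances are taken in the maximum norm. Let $D_k$ be the union of the tiles $P_{k'}$ with $|k'-k|\le4$. For $D=P_k$ or $D=D_k$ we use the following notation:

- $\widehat D\subset\Lambda$ is the open box obtained by adding to $D$ the adjacent tiles;
- $F_D$ is the set of points at distance at least $r/3$ from $D$;
- $\varphi_D$ is a smooth cut-off with values in $[0,1]$ and uniformly bounded first and second derivatives, equal to $1$ outside $F_D$ and to $0$ at distance at least $2r/3$ from $D$.

Let $z=E+\mathrm i\varepsilon$. By (3.8) and Markov's inequality, if $A$ is large then
$$
\big\|1_D(H_\omega^{\widehat D}-z)^{-1}1_{F_D}\big\|\le\varepsilon\quad\text{for all these sets }D,\tag{4.2}
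$$
except on an event of probability at most $C\varepsilon^4$. That event contributes at most $CL^{2d}\varepsilon^4$ to (4.1).

Assume (4.2). For any partition of $\Lambda$ into tiles and at most one set $D_k$, we show that
$$
\mathcal N\le\sum_D\mathcal N_{\widehat D}(I').\tag{4.3}
$$
Suppose not. By counting dimensions, there is a unit vector $u$ in the spectral subspace of $H^\Lambda_\omega$ for $I$ with the following property. If $f=(H^\Lambda_\omega-z)u$, then every $\varphi_Df$ is orthogonal to the spectral subspace of $H^{\widehat D}_\omega$ for $I'$. We have $\|f\|^2\le2\varepsilon^2$, $\|\nabla u\|\le C$, and
$$
(H_\omega^{\widehat D}-z)(\varphi_Du)=\varphi_Df-[\Delta,\varphi_D]u .
$$
The commutator term is supported in $F_D$. Hence (4.2) gives $\|1_Du\|\le\|\varphi_Df\|/(M\varepsilon)+C\varepsilon$. Summing the squares, we get $1\le4(3^d+1)M^{-2}+Cn\varepsilon^2$. Since $n\varepsilon^2\le\varepsilon_0^2$, this is false for small $\varepsilon_0$, and (4.3) is proved.

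Set $\mathcal N_k=\mathcal N_{\widehat P_k}(I')$, and call $P_k$ *resonant* if $\mathcal N_k\ge1$. By (3.3), Lemma 3.2 and Theorem 3.5,
$$
\mathbb E\mathcal N_k\le\mathbb E\mathcal N_k^2\le C(\varepsilon r^d+\varepsilon^2r^{4d})\le C\varepsilon r^d .
$$
We distinguish two cases.

*Case 1: some $D_k$ contains all resonant tiles.* Then $\mathcal N\le\mathcal N_{\widehat D_k}(I')$ by (4.3). By Lemma 3.2 and Theorem 3.5, this case contributes at most $Cnr^{4d}\varepsilon^2\le CL^dr^{3d}\varepsilon^2$.

*Case 2: for every $k$ there is a resonant tile $P_{k'}$ with $|k'-k|>4$.* Then (4.3) gives
$$
\mathcal N^2\le\sum_{|k-k'|>4}\mathcal N_k\mathcal N_{k'}+9^d\sum_k\mathcal N_k^2\le(1+9^d)\sum_{|k-k'|>4}\mathcal N_k^2\mathcal N_{k'} .
$$
The two factors in each term of the last sum are independent, because the boxes are at distance at least $2r>\ell$. This case contributes at most $Cn^2\varepsilon^2r^{2d}\le CL^{2d}\varepsilon^2$, and (4.1) follows.

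If $\varepsilon>\varepsilon_0L^{-d}$, we divide $I$ into at most $C|I|L^d$ intervals of length between $\varepsilon_0L^{-d}$ and $2\varepsilon_0L^{-d}$. By (3.3) and (4.1), the number of eigenvalues in each has bounded second moment. Minkowski's inequality then gives $\mathbb E\mathcal N^2\le C(|I|L^d)^2$.

This proves the main inequality of the corollary, and (1.2) in the stated range. For the last assertion, set $\xi=|I|L^d\le1$ and note that $L^{-d}\big|\log|I|\big|^{3d}\le C(1+|\log\xi|^{3d})$. ∎
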